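\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\renewcommand{\theenumi}{{\upshape(\roman{enumi})}}
\renewcommand{\labelenumi}{\theenumi}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
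\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title{Singularities that force general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $n\geq 2$ there are isolated complex
hypersurface singularities that occur only on varieties of general type. In
particular, not every singularity occurs on a rational variety. The examples
are ordinary points of large multiplicity with general terms of higher order.
We also show that the obstruction disappears after multiplication by a line: if
$X$ is any affine variety, then $X\times\A^1$ has a surjective \'etale morphism
to a rational variety.
\end{abstract}

\maketitle

\section*{Introduction}

Let $R$ be a complete local $\C$-algebra. A \emph{model} of $R$ is a complex
variety $X$ with a closed point $x$ such that $\widehat{\sO}_{X,x}\cong R$. The
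following facts are classical.
\begin{enumerate}
\item Every isolated singularity has a model, and any two models have a common
\'etale neighborhood \cite{samuel,artin}.
\item Every reduced curve singularity has a rational model. It is obtained by
pinching the affine line along a finite subscheme, cf.\ \cite[Ch.~IV]{serre}.
\item Let $f_d(x_0,\dots,x_n)$ be a nonsingular form of degree $d$, with
$n\geq 2$. The cone $f_d=0$ is ruled. If $f_{d+1}$ is a form of degree $d+1$
that is prime to $f_d$, then projection from the origin shows that
$f_d+f_{d+1}=0$ is rational.
\end{enumerate}
This raises the question whether \emph{every} algebraic singularity has a
rational model. Equivalently, is every variety \'etale-locally isomorphic to a
rational variety? The last example shows that the tangent cone of an ordinary
multiple point gives no obstruction.

In this paper we answer the question negatively in all dimensions $n\geq 2$.
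The failure is as strong as it can be: one singular point can force the whole
variety to be of general type.

Let $S=\C[[x_0,\dots,x_n]]$, with maximal ideal $\n$. By the \emph{canonical
volume} of an $n$-dimensional variety we mean
\[
\vol(K_Y)=\limsup_{m\to\infty}\frac{h^0(Y,mK_Y)}{m^n/n!},
\]
where $Y$ is any smooth projective variety birational to it. The variety is of
general type if this number is positive.

\begin{theoremalpha}[General type]\label{T:MAIN}
Fix $n\geq 2$. For every sufficiently large $d$ there is an integer
$e=O\bigl((\log d)^3\bigr)$ with the following property. Let
$f_d\in\C[x_0,\dots,x_n]$ be a nonsingular form of degree $d$ and let
$k\subset\C$ be the field generated by its coefficients. Then there is a dense
Zariski-open subset
\[
\Omega\subseteq \n^{d+1}/\n^{d+e+1},
\]
defined over $k$, such that whenever $g\in\n^{d+1}$ has its class in $\Omega$,
every model of $S/(f_d+g)$ is of general type. The canonical volume of every
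model is at least
\[
2^{-n}\,d\,(d-n-3)^{n-1}.
\]
\end{theoremalpha}

Nothing is assumed about the model away from the marked point. These
singularities therefore occur on no rational, unirational or uniruled variety,
and on no variety of Kodaira dimension less than $n$, whatever other
singularities are allowed. They can be defined by polynomials with rational
coefficients. The bound on the volume is optimal up to a factor
$O\bigl((\log d)^3\bigr)$, cf.\ Example~\ref{E:volume}.

The second result says that one additional smooth direction removes the
obstruction.

\begin{theoremalpha}[Stabilization]\label{T:STABLE}
Let $X$ be an affine variety. There exist a rational quasi-affine variety $Z$
and a surjective \'etale morphism $X\times\A^1\to Z$. In particular, if $R$ has
a model, then $R[[s]]$ has a rational model.
\end{theoremalpha}

Let us describe the proof of Theorem~\ref{T:MAIN}. Hodge theory shows that a
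projective model carries canonical forms with prescribed leading terms at the
singular point. We use $O(\log d)$ such forms, each with a pole of order at most
three on the blow-up, and we call their germs a \emph{frame}. If the model is
not of general type, then no nonzero homogeneous expression in these germs
vanishes to unexpectedly high order. This is a condition on the complete local
ring alone. We show that it forces the singularity to be defined over a field
of transcendence degree $O\bigl(d^n(\log d)^3\bigr)$ over $k$. A general
singularity with tangent cone $f_d=0$ has more moduli than that.

The problem of finding a simplest model has been studied for class groups.
Parameswaran and Srinivas found factorial models of isolated complete
intersection singularities \cite{parameswaran-srinivas}, and Parameswaran and
van Straten found models of normal surface singularities with class group
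generated by the canonical class \cite{parameswaran-van-straten}. For the
birational type, the results that we know of concern subvarieties with
\emph{positive} normal bundle. The formal neighborhood of such a subvariety can
determine the function field \cite{hironaka-matsumura}, and a curve of
sufficiently high self-intersection forces a surface to be ruled
\cite{hartshorne}. In Theorem~\ref{T:MAIN} the exceptional divisor has
\emph{negative} normal bundle, and its formal neighborhood is far from
determining the function field. We are not aware of an earlier result of this
kind, even for surfaces.

Several known ideas enter the proofs. The lifting of canonical forms is a case
of the injectivity theorems of Esnault--Viehweg and Ambro
\cite{esnault-viehweg,ambro}. Bounding the dimension of a Zariski closure by
means of orders of vanishing is a standard step in algebraicity criteria, see
for instance \cite{bost}. The moduli that we count are deformations of positive
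weight of the cone in the sense of Pinkham \cite{pinkham}. The proof of
Theorem~\ref{T:STABLE} combines an affine modification, cf.\
\cite{kaliman-zaidenberg}, with the existence of pushouts of \'etale morphisms
along open immersions \cite[Thm.~C]{rydh}.

\subsection*{Outline}
In Section~\ref{S:forms} we construct canonical forms with prescribed jets. In
Section~\ref{S:frames} we define frames and reduce Theorem~\ref{T:MAIN} to the
non-existence of \emph{tight} frames. In Section~\ref{S:tight} we show that a
tight frame is governed by equations of small degree, and in
Section~\ref{S:fields} we deduce Theorem~\ref{T:MAIN}.
Theorem~\ref{T:STABLE} is proved in Section~\ref{S:stable}, which is independent
of the other sections. Appendix~\ref{A:lemmas} contains two elementary lemmas.

A \emph{variety} is an integral separated scheme of finite type over $\C$.

\setcounter{tocdepth}{1}
\tableofcontents

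\section{Canonical forms at an ordinary multiple point}\label{S:forms}

In this section we show that every projective model of an ordinary multiple
point has many canonical forms. We keep the following notation until the end of
Section~\ref{S:fields}.

\begin{notation}\label{N:R}
Let $n\geq 2$ and $d\geq 2n+12$. Let $f_d$ be a nonsingular form of degree $d$,
let $k$ be the field generated by its coefficients, and let $E\subset\PP^n$ be
the smooth connected hypersurface $f_d=0$. For $g\in\n^{d+1}$ we write
\[
f=f_d+g,\qquad R=S/(f),\qquad \m=\n R.
\]
The associated graded ring of $R$ is the domain $G=\C[x_0,\dots,x_n]/(f_d)$.
Hence $R$ is a domain and the $\m$-adic order, denoted $\ord$, is a valuation.

Let $\mathcal{Y}\to\Spec R$ be the blow-up of $\m$. Its closed fiber is the
Cartier divisor $E$, and $\ord$ is the order of vanishing along $E$. Since $E$
is smooth and contains all closed points of $\mathcal{Y}$, the scheme
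$\mathcal{Y}$ is regular. Thus $R$ is an isolated hypersurface singularity of
dimension $n\geq2$. In particular it is normal and Gorenstein.
\end{notation}

Let $(X,x)$ be a model of $R$. Take the projective closure of an affine
neighborhood of $x$ and resolve the singularities other than $x$. This changes
neither the function field nor the local ring at $x$, so we may assume that $X$
is projective and that $X\setminus\{x\}$ is smooth. Let $\pi\colon Y\to X$ be the
blow-up of $x$. Then $Y$ is smooth, the exceptional divisor is $E$, and
adjunction gives
\[
\pi^*\omega_X=\omega_Y\bigl((d-n)E\bigr).
\]
Fix a generator $\eta$ of $\omega_X$ at $x$. A section $\sigma$ of
$\omega_X^{\otimes m}$ then has a germ $\sigma/\eta^m\in\sO_{X,x}\subset R$.
Since $X$ is normal, we have for $m\geq 1$ and every integer $j$
\begin{equation}\label{E:sections}
H^0(Y,mK_Y+jE)=\bigl\{\sigma\in H^0(X,\omega_X^{\otimes m}) :
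\ord(\sigma/\eta^m)\geq m(d-n)-j\bigr\}.
\end{equation}

\begin{lemma}\label{L:lifting}
The map $H^0(X,\omega_X)\to R/\m^{d-n-1}$ given by $\sigma\mapsto\sigma/\eta$ is
surjective.
\end{lemma}

\begin{proof}
Let $U=Y\setminus E$. The logarithmic Hodge spectral sequence of $(Y,E)$
degenerates \cite[Cor.~3.2.13]{deligne}, so the natural map
\[
H^1\bigl(Y,\omega_Y(E)\bigr)\to
\mathbb{H}^{n+1}\bigl(Y,\Omega^\bullet_Y(\log E)\bigr)
=\mathbb{H}^{n+1}(U,\Omega^\bullet_U)
\]
is injective. This map factors through $H^1(U,\omega_U)$, and hence through
$H^1(Y,\pi^*\omega_X)$. Therefore
$H^1(Y,\omega_Y(E))\to H^1(Y,\pi^*\omega_X)$ is injective, and
\[
H^0(X,\omega_X)=H^0(Y,\pi^*\omega_X)\to
H^0\bigl(Y,\pi^*\omega_X/\omega_Y(E)\bigr)
\]
is surjective. The quotient sheaf is supported on $E$, so any
$\varphi\in\sO_{X,x}$ defines a global section $\varphi\eta$ of it. If $\sigma$
lifts this section, then $\sigma-\varphi\eta$ lies in $\omega_Y(E)$ near $E$.
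This means that $\ord(\sigma/\eta-\varphi)\geq d-n-1$.
\end{proof}

\section{Frames}\label{S:frames}

In this section we reduce Theorem~\ref{T:MAIN} to a statement about the ring
$R$. We will apply Lemma~\ref{L:lifting} to a short list of monomials.

\begin{notation}\label{N:monomials}
Let $b=d-n-3$ and $\ell=\lfloor\log_2 b\rfloor$. Note that $b\geq 6$ and
$d\leq 2b$. Let $p_0,\dots,p_r$ be the following list, with repetitions allowed
and numbered so that $p_0=x_0^b$:
\begin{enumerate}
\item $x_i^{b-1}x_j$ for $0\leq i,j\leq n$,
\item $x_i^{b+1}$ for $0\leq i\leq n$,
\item $x_0^{b-2^s}x_i^{2^s}$ for $1\leq i\leq n$ and $1\leq s\leq\ell$.
\end{enumerate}
Thus $r+1=(n+1)(n+2)+n\ell$. We also put
\[
\mu=n\ell+4,\qquad q=32^n\mu,\qquad M=2\mu q,\qquad c=6M.
\]
For fixed $n$ we have $r=O(\log d)$ and $c=O\bigl((\log d)^2\bigr)$. We write
$\C[T]_M$ for the space of forms of degree $M$ in $T_0,\dots,T_r$.
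\end{notation}

The monomials in (i) and (ii) will embed the formal neighborhood of $E$. Those
in (iii) make the equations of the image of $E$ have small degree.

\begin{definition}\label{D:frame}
A \emph{frame} of $R$ is a tuple $w=(w_0,\dots,w_r)$ of elements of $R$ with
$w_i\equiv p_i \pmod{\m^{\deg p_i+1}}$ for all $i$. It is \emph{tight} if for
every $F\in\C[T]_M$,
\[
F(w)\in\m^{Mb+c}\quad\Longrightarrow\quad F(w)=0.
\]
We let $Z(w)\subseteq\PP^r$ be the closed subvariety defined by the prime ideal
generated by all homogeneous polynomials $F$, of any degree, with $F(w)=0$.
\end{definition}

Consider the morphism $E\to\PP^r$ whose $i$th coordinate is $p_i$ if
$\deg p_i=b$, and zero otherwise. It is a closed immersion because of the
monomials in (i). Denote its image by $E_0$. This variety has dimension $n-1$
and degree $db^{n-1}$, and it is defined over $k$.

\begin{lemma}\label{L:embedding}
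A frame $w$ defines a morphism $\psi\colon\mathcal{Y}\to\PP^r$ with dense image
in $Z(w)$. It restricts to the isomorphism $E\to E_0$ above. For every closed
point $y\in E$, the homomorphism
\[
\widehat{\sO}_{Z(w),\psi(y)}\to\widehat{\sO}_{\mathcal{Y},y}
\]
is surjective. In particular, $E_0\subset Z(w)$ and $\dim Z(w)\geq n$.
\end{lemma}

\begin{proof}
Write $w[p]$ for an entry of $w$ belonging to the monomial $p$. Let $y\in E$ be a
closed point in the chart where $x_i$ generates $\m\sO_{\mathcal{Y}}$. At $y$,
the element $w[x_i^b]$ is a unit times $x_i^b$. The entries of $w$ therefore
generate the invertible ideal $\m^b\sO_{\mathcal{Y}}$ at all closed points, and
hence everywhere. This gives $\psi$. Its restriction to $E$ and the closure of
its image are as stated by construction.

At $y$, the quotient $w[x_i^{b-1}x_j]/w[x_i^b]$ restricts to $x_j/x_i$ on $E$,
and the quotient $w[x_i^{b+1}]/w[x_i^b]$ generates the ideal of $E$. Thus $\psi$
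induces a surjection of cotangent spaces at $y$, and so also of complete local
rings.
\end{proof}

\begin{proposition}\label{P:dichotomy}
If $R$ has no tight frame, then every model of $R$ has canonical volume at least
$2^{-n}db^{n-1}$.
\end{proposition}

\begin{proof}
Let $X$, $Y$ and $\eta$ be as in Section~\ref{S:forms}. As $d-n-1=b+2$,
Lemma~\ref{L:lifting} gives $\sigma_0,\dots,\sigma_r\in H^0(X,\omega_X)$ such
that the germs $w_i=\sigma_i/\eta$ form a frame. By \eqref{E:sections}, the
$\sigma_i$ are sections of $K_Y+3E$.

The closure of the image of the rational map $Y\dashrightarrow\PP^r$ given by
the $\sigma_i$ is $Z(w)$. Hence $\dim Z(w)=n$ by Lemma~\ref{L:embedding}. Choose
$i$ with $\deg p_i=b+1$. The hyperplane $T_i=0$ contains $E_0$. It does not
contain $Z(w)$, since $w_i\neq 0$. So $E_0$ is a component of a hyperplane
section of $Z(w)$. As $h^0(Y,m(K_Y+3E))$ is at least the value at $m$ of the
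Hilbert function of $Z(w)$, we obtain
\[
\vol(K_Y+3E)\geq\deg Z(w)\geq\deg E_0=db^{n-1}.
\]

Since $w$ is not tight, there is an $F\in\C[T]_M$ with $F(w)\neq 0$ and
\[
\ord F(w)\geq Mb+c=M(d-n)+3M.
\]
By \eqref{E:sections}, $F(\sigma)$ is a nonzero section of $M(K_Y-3E)$. Thus
$2MK_Y$ is linearly equivalent to the sum of $M(K_Y+3E)$ and an effective
divisor. It follows that $2^n\vol(K_Y)\geq\vol(K_Y+3E)\geq db^{n-1}$.
\end{proof}

\section{Equations for tight frames}\label{S:tight}

In this section we show that if $w$ is tight, then $Z(w)$ has dimension $n$ and
is a component of the set defined by its equations of degree $M$. We begin with
the equations of $E_0$.

Let $P=\C[t_1,\dots,t_r]$, with $t_j=T_j/T_0$, and let
$\C[u]=\C[u_1,\dots,u_n]$, with $u_i=x_i/x_0$. Define $\rho\colon P\to\C[u]$ by
$\rho(t_j)=p_j(1,u)$ if $\deg p_j=b$, and $\rho(t_j)=0$ otherwise. The ideal of
$E_0$ in the chart $T_0\neq0$ is the prime ideal
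\[
\q=\rho^{-1}\bigl(f_d(1,u)\,\C[u]\bigr).
\]

\begin{lemma}\label{L:digits}
With this notation,
\begin{enumerate}
\item every polynomial of degree at most $\delta$ in $\C[u]$ is the image under
$\rho$ of a polynomial of degree at most $2\delta/b+n\ell$, and
\item the ideal $\q$ is generated by polynomials of degree at most $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $1\leq i\leq n$ and $0\leq s\leq \ell$, choose one of the variables $t_j$
with image $u_i^{2^s}$ and call it $t_{i,s}$. Binary expansion writes
$u_i^\alpha$ as the product of $\lfloor\alpha/2^\ell\rfloor$ factors
$u_i^{2^\ell}$ and at most $\ell$ factors $u_i^{2^s}$ with $s<\ell$. As
$2^\ell>b/2$, this proves (i), and the lift involves only the variables
$t_{i,s}$.

Since $d\leq 2b$, every polynomial of degree at most $d$ has such a lift of
degree at most $\mu$. The kernel of $\rho$ is generated by the quadrics
$t_{i,s+1}-t_{i,s}^2$ and, for each remaining variable $t_j$, the difference
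between $t_j$ and the lift of $\rho(t_j)$. Adding the lift of $f_d(1,u)$ gives
generators of $\q$.
\end{proof}

Let $h(i)=\dim G_i$. This is a non-decreasing function, as $G$ is a domain. It
is also the dimension of the image in $\C[u]/(f_d(1,u))$ of the polynomials of
degree at most $i$. The ring $G$ is free over a polynomial ring in $n$
variables, with generators in degrees $0,\dots,d-1$. Hence, for $i\geq d$,
\[
h(i)=\frac{1}{(n-1)!}\sum_{j=0}^{d-1}\prod_{s=1}^{n-1}(i-j+s).
\]
If $\delta\geq 2d$ and $j<d$, then $16\delta-j+s\leq 32(\delta-j+s)$. Therefore
\begin{equation}\label{E:doubling}
h(16\delta)\leq 32^{n-1}h(\delta)\qquad\text{for $\delta\geq 2d$.}
\end{equation}

\begin{proposition}\label{P:component}
Let $w$ be a tight frame and let $I=\{F\in\C[T]_M : F(w)=0\}$. Then $Z(w)$ has
dimension $n$ and is an irreducible component of the zero set
$V(I)\subseteq\PP^r$.
\end{proposition}

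\begin{proof}
Let $Z'$ be an irreducible component of $V(I)$ containing $Z(w)$, with its
reduced structure. By Lemma~\ref{L:embedding}, it suffices to show that
$\dim Z'\leq n$. Suppose that $\dim Z'\geq n+1$. Let $H$ be the dimension of the
image of $\C[T]_M$ in the homogeneous coordinate ring of $Z'$. We estimate $H$
in two ways. Put $\delta=Mb/8$. This is an integer, and $\delta\geq 2d$ since
$M\geq 32$.

As $w$ is tight, $\C[T]_M/I$ injects into $\m^{Mb}/\m^{Mb+c}$. Moreover
$Mb+c\leq 2Mb=16\delta$. Using \eqref{E:doubling} we obtain
\begin{equation}\label{E:upper}
H\leq\dim\C[T]_M/I\leq c\,h(16\delta)\leq 12\mu q\cdot 32^{n-1}h(\delta).
\end{equation}

For the lower bound, let $A$ be the local ring of $Z'$ at the generic point of
$E_0$. It has dimension at least two and maximal ideal $\q A$. By
Lemma~\ref{L:digits}(ii) and prime avoidance, $A$ has a system of parameters
$g_1,g_2,\dots$ consisting of images of polynomials of degree at most $\mu$. By
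Lemma~\ref{L:digits}(i), there are polynomials $a_1,\dots,a_{h(\delta)}\in P$ of
degree at most
\[
2\delta/b+n\ell=M/4+n\ell\leq M/2
\]
that are linearly independent over $\C$ modulo $\q$. The products
\[
a_\lambda\, g_1^i g_2^j,\qquad 1\leq\lambda\leq h(\delta),\quad i+j\leq q,
\]
have degree at most $M/2+\mu q=M$. They are linearly independent in $A$ by
Lemma~\ref{L:parameters}. Thus
\begin{equation}\label{E:lower}
H\geq\tfrac12 q^2h(\delta).
\end{equation}

Together, \eqref{E:upper} and \eqref{E:lower} give $q\leq 24\cdot 32^{n-1}\mu$.
This contradicts $q=32^n\mu$.
\end{proof}

Next we recover the singularity from $Z(w)$. For a closed subscheme $D$ of a
scheme, we write $jD$ for the subscheme defined by the $j$th power of its ideal.

\begin{lemma}\label{L:recovery}
Let $w$ be a frame with $\dim Z(w)=n$ and let $N\to Z(w)$ be the normalization.
There is an irreducible component $E_1$ of the preimage of $E_0$ such that,
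giving $E_1$ its reduced structure,
\[
R\cong\varprojlim_j H^0(jE_1,\sO_{jE_1}).
\]
\end{lemma}

\begin{proof}
The scheme $\mathcal{Y}$ is normal and dominates $Z(w)$, so $\psi$ lifts to
$\psi'\colon\mathcal{Y}\to N$. The restriction of $\psi'$ to $E$ is a closed
immersion because that of $\psi$ is. Its image $E_1$ has dimension $n-1$ and is
therefore a component of the preimage of $E_0$.

Let $y\in E$ be a closed point. By Lemma~\ref{L:embedding}, the map
$\widehat{\sO}_{N,\psi'(y)}\to\widehat{\sO}_{\mathcal{Y},y}$ is surjective. Both
rings have dimension $n$, and the first is a domain because $N$ is a normal
variety. So the map is an isomorphism. As $E\to E_1$ is an isomorphism, it
identifies the ideals of $E_1$ and $E$.

It follows that $jE\to jE_1$ is a bijective morphism of $\C$-schemes of finite
type that induces isomorphisms of complete local rings at closed points. Hence
it is an isomorphism. Finally, $R$ is complete and normal, so the theorem on
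formal functions gives
$R=H^0(\mathcal{Y},\sO_{\mathcal{Y}})=\varprojlim_j H^0(jE,\sO_{jE})$.
\end{proof}

\section{Fields of definition}\label{S:fields}

In this section we bound the number of moduli of singularities with a tight
frame and prove Theorem~\ref{T:MAIN}. For a field automorphism $\tau$ of $\C$,
let $f^\tau$ be the power series obtained by applying $\tau$ to the coefficients
of $f$.

\begin{proposition}\label{P:descent}
Suppose that $R=S/(f)$ has a tight frame. Then there is an algebraically closed
field $k_0$, with $k\subseteq k_0\subset\C$, such that
\begin{enumerate}
\item $\trdeg(k_0/k)\leq (r+2)\,c\,\binom{d+c+n}{n}$, and
\item for every automorphism $\tau$ of $\C$ over $k_0$, the $\C$-algebras
$S/(f^\tau)$ and $S/(f)$ are isomorphic.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w$ be a tight frame and lift it to a tuple $\widetilde{w}$ of elements of
$\n^b$. Let $f'$ be the sum of the terms of $f$ of degree less than $d+c$, and
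let $w_i'$ be the sum of the terms of $\widetilde{w}_i$ of degree less than
$b+c$. Let $k_0$ be the algebraic closure of the field generated over $k$ by the
coefficients of these $r+2$ polynomials. Each of them has terms in at most $c$
degrees, all less than $d+c$. This gives (i).

Let $F\in\C[T]_M$. Then $F(\widetilde{w})$ and $F(w')$ lie in $\n^{Mb}$ and are
congruent modulo $\n^{Mb+c}$. A multiple $af$ or $af'$ lies in $\n^{Mb}$ if and
only if $a\in\n^{Mb-d}$, and in that case $af\equiv af'$ modulo $\n^{Mb+c}$. By
tightness, the space $I$ of Proposition~\ref{P:component} is therefore
\begin{align*}
I&=\bigl\{F\in\C[T]_M : F(\widetilde{w})\in(f)+\n^{Mb+c}\bigr\}\\
 &=\bigl\{F\in\C[T]_M : F(w')\in(f')+\n^{Mb+c}\bigr\}.
\end{align*}
The second description shows that $I$ is defined over $k_0$.

As $k_0$ is algebraically closed, the irreducible components of $V(I)$ are
defined over $k_0$. By Proposition~\ref{P:component}, $Z(w)$ is one of them. Its
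normalization $N$ is then defined over $k_0$. Since $E_0$ is defined over $k$,
the subvariety $E_1\subset N$ of Lemma~\ref{L:recovery} is defined over $k_0$ as
well.

An automorphism $\tau$ of $\C$ over $k_0$ thus induces compatible
$\tau$-semilinear automorphisms of the rings $H^0(jE_1,\sO_{jE_1})$. By
Lemma~\ref{L:recovery}, it induces a $\tau$-semilinear automorphism of $R$.
Composing this with the map $S/(f^\tau)\to R$ that applies $\tau^{-1}$ to the
coefficients, we obtain an isomorphism of $\C$-algebras.
\end{proof}

We now put
\[
e=2^n(r+2)c+1,\qquad J=\n^{d+1}/\n^{d+e+1}.
\]
Then $e=O\bigl((\log d)^3\bigr)$. In the rest of this section we assume that $d$
is so large, in terms of $n$ only, that
\begin{equation}\label{E:large}
c\leq d\qquad\text{and}\qquad (n+2)\binom{e+n+2}{n+1}<\binom{d+n}{n}.
\end{equation}
We use the monomial basis to view $J$ as an affine space. A point of $J$ is
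\emph{generic} if its coordinates are algebraically independent over $k$.

\begin{lemma}\label{L:generic}
If the class of $g$ in $J$ is generic, then $S/(f_d+g)$ has no tight frame.
\end{lemma}

\begin{proof}
Suppose that there is a tight frame and let $k_0$ be as in
Proposition~\ref{P:descent}. We have $\dim J\geq e\binom{d+n}{n}$. Since
$c\leq d$, we also have
\[
\trdeg(k_0/k)\leq 2^n(r+2)c\binom{d+n}{n}=(e-1)\binom{d+n}{n}.
\]
Hence there are $t=\binom{d+n}{n}$ coefficients of $f$, in degrees at most
$d+e$, that are algebraically independent over $k_0$. The field $k_0$ is
countable, so automorphisms of $\C$ over $k_0$ take these coefficients to any
other algebraically independent $t$-tuple. Such tuples are Zariski dense in
$\C^t$. Thus the set
\[
\Sigma=\bigl\{f^\tau \bmod \n^{d+e+1} : \tau\in\operatorname{Aut}(\C/k_0)\bigr\}
\subset S/\n^{d+e+1}
\]
has Zariski closure of dimension at least $\binom{d+n}{n}$.

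On the other hand, $f$ and $f^\tau$ lie in $\n^2$, so an isomorphism
$S/(f)\cong S/(f^\tau)$ lifts to an automorphism of $S$. Hence
$f^\tau=v\cdot f(\varphi_0,\dots,\varphi_n)$ for some $v\in S$ and
$\varphi_i\in\n$. As $f\in\n^d$, the class of this expression modulo
$\n^{d+e+1}$ is a polynomial function of the classes of
$v,\varphi_0,\dots,\varphi_n$ modulo $\n^{e+2}$. So $\Sigma$ is contained in the
image of an affine space of dimension at most $(n+2)\binom{e+n+2}{n+1}$ under a
morphism. This contradicts \eqref{E:large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:MAIN}]
By Proposition~\ref{P:dichotomy}, it is enough to find a dense open
$\Omega\subseteq J$, defined over $k$, such that $S/(f_d+g)$ has no tight frame
when the class of $g$ lies in $\Omega$.

For $\nu\geq\max(Mb+c,\,d+e+1)$, consider the affine space of tuples
$(g,w_0,\dots,w_r)$ in $S/\n^\nu$ with $g\in\n^{d+1}$ and
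$w_i\in p_i+\n^{\deg p_i+1}$. Let $\mathcal{T}_\nu$ be the subset where the two
linear maps
\begin{align*}
\C[T]_M&\to S/\bigl((f_d+g)+\n^{\nu}\bigr),\\
\C[T]_M&\to S/\bigl((f_d+g)+\n^{Mb+c}\bigr),
\end{align*}
given by $F\mapsto F(w)$, have the same kernel. Equivalently, they have the same
rank. So $\mathcal{T}_\nu$ is constructible and defined over $k$. Truncation
maps $\mathcal{T}_{\nu+1}$ to $\mathcal{T}_\nu$. By Krull's intersection
theorem, an element of $\varprojlim\mathcal{T}_\nu$ is precisely a series
$g\in\n^{d+1}$ together with a lift, with leading terms $p_i$, of a tight frame
of $S/(f_d+g)$.

Let $B_\nu\subseteq J$ be the image of $\mathcal{T}_\nu$. It is constructible
and defined over $k$. Suppose that every $B_\nu$ is dense, and fix a generic
point $\xi\in J$. Then $\xi\in B_\nu$ for all $\nu$. The fibers of the
$\mathcal{T}_\nu$ over $\xi$ form an inverse system of non-empty constructible
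sets, and its limit is non-empty by Lemma~\ref{L:limits}. This contradicts
Lemma~\ref{L:generic}. Hence some $B_\nu$ is not dense, and we take $\Omega$ to
be the complement of its closure.
\end{proof}

We close the section with two examples.

\begin{example}[Sharpness of the volume bound]\label{E:volume}
Let $g$ be a general polynomial with terms in degrees $d+1,\dots,d+e$, and let
$X\subset\PP^{n+1}$ be the closure of $f_d+g=0$. The class of $g$ lies in
$\Omega$, and by Bertini's theorem the origin is the only singular point of $X$.
On its blow-up $Y$, with hyperplane class $L$, the divisor
\[
K_Y=(e-2)L+(d-n)(L-E)
\]
is nef. Hence
\[
\vol(K_Y)=(d+e)(d+e-n-2)^n-d(d-n)^n=O\bigl(d^n(\log d)^3\bigr).
\]
Thus the infimum of the canonical volumes of all models of this singularity is
$d^{\,n+o(1)}$.
\end{example}

\begin{example}[Rational coefficients]
Take $f_d=x_0^d+\dots+x_n^d$. Rational points are dense in $J$, so we can choose
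$g\in\Q[x_0,\dots,x_n]$ with class in $\Omega$. Every geometrically integral
variety over a number field that has this singularity at one complex point is
of general type. The Bombieri--Lang conjecture \cite{lang} then predicts that
the rational points of such a variety are never Zariski dense.
\end{example}

\begin{remark}
The multiplicities allowed by \eqref{E:large} are very large, and we have not
tried to optimize them. The proof uses characteristic zero in
Lemma~\ref{L:lifting}. It also needs canonical forms with poles along $E$, so it
says nothing about models of rational singularities.
\end{remark}

\section{Products with the affine line}\label{S:stable}

In this section we prove Theorem~\ref{T:STABLE}. We use the following case of
\cite[Thm.~C and Lem.~2.1]{rydh}. Let $U'\to X'$ be an open immersion and let
$U'\to U$ be an \'etale morphism, all three being varieties. Then the pushout
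$Z=X'\amalg_{U'}U$ exists as a quasi-separated algebraic space. The morphism
$U\to Z$ is an open immersion with preimage $U'$ in $X'$. The morphism $X'\to Z$
is \'etale, and it is an isomorphism over every closed subspace disjoint from
$U$.

\begin{proof}[Proof of Theorem~\ref{T:STABLE}]
Write $X=\Spec B$. Choose a polynomial subring $A\subseteq B$ over which $B$ is
finite, and an element $\beta\in B$ generating the fraction field of $B$ over
that of $A$. Let $P\in A[y]$ be the minimal polynomial of $\beta$. Then
$P'(\beta)\neq0$, so $B/P'(\beta)A[\beta]$ is a finitely generated torsion
$A$-module. Choose $0\neq\gamma\in A$ with
\begin{equation}\label{E:conductor}
\gamma B\subseteq P'(\beta)A[\beta].
\end{equation}
Then $B_\gamma=A_\gamma[y]/(P)$ is finite \'etale over $A_\gamma$. Define a
homomorphism of $A$-algebras
\[
\theta\colon A[y]\to B[s],\qquad \theta(y)=\beta+\gamma^2s.
\]
After inverting $\gamma$ it gives a finite surjective \'etale morphism
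\[
U'=\Spec B_\gamma[s]\longrightarrow U=\Spec A_\gamma[y].
\]
Let $X'=\Spec B[s]=X\times\A^1$ and let $Z=X'\amalg_{U'}U$. The morphism
$X'\to Z$ is \'etale and surjective. So $Z$ is reduced, irreducible and of
finite type over $\C$, and it contains the rational variety $U$ as a dense open
subspace. It remains to show that $Z$ is a quasi-affine scheme.

Let $b_1,\dots,b_m$ generate the $\C$-algebra $B$. By \eqref{E:conductor} there
are $Q_1,\dots,Q_m,V\in A[y]$ with $Q_i(\beta)=\gamma b_i$ and
$V(\beta)P'(\beta)=\gamma$. Taylor expansion at $\beta$ gives
\[
\theta(Q_i)\equiv\gamma b_i \pmod{\gamma^2},\qquad
\theta(VP)\equiv\gamma^3s \pmod{\gamma^4}.
\]
Let $C\subseteq A_\gamma[y]$ be the subalgebra generated by $A[y]$, the
$Q_i/\gamma$ and $VP/\gamma^3$. The congruences show that $\theta$ maps $C$ into
$B[s]$ and that $C\to B[s]/(\gamma)$ is surjective.

The morphisms $U\to\Spec C$ and $X'\to\Spec C$ agree on $U'$ and hence induce
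$Z\to\Spec C$. Over the open set $\gamma\neq 0$ this is the identity of $U$. The
closed subspace $\gamma=0$ of $Z$ is disjoint from $U$, so it is isomorphic to
$\Spec B[s]/(\gamma)$, and it maps to $\Spec C$ by a closed immersion. Thus
every fiber of $Z\to\Spec C$ is either empty or the spectrum of the residue
field. Being of finite type, this morphism is a monomorphism. In particular it
is separated and quasi-finite, and so quasi-affine by Zariski's Main Theorem
\cite[Thm.~II.6.15]{knutson}.
\end{proof}

\appendix

\section{Two elementary lemmas}\label{A:lemmas}

In this appendix we prove two standard facts in the form in which they were
used above.

\begin{lemma}\label{L:parameters}
Let $(A,\m_A)$ be a noetherian local $\C$-algebra with a system of parameters
$g_1,\dots,g_m$. Let $a_1,\dots,a_t\in A$ have $\C$-linearly independent images
in $A/\m_A$. Then the products $a_\lambda g_1^{i_1}\cdots g_m^{i_m}$ are
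linearly independent over $\C$.
\end{lemma}

\begin{proof}
A non-trivial relation has the form $\sum_\alpha c_\alpha g^\alpha=0$, where
each $c_\alpha$ is zero or a unit and not all are zero. Let $\nu$ be the least
value of $|\alpha|$ with $c_\alpha\neq 0$. The terms with $|\alpha|>\nu$ lie in
$\m_A\cdot(g_1,\dots,g_m)^\nu$. Absorbing them into the terms of degree $\nu$,
we obtain a homogeneous relation among the $g_i$ in which some coefficient is a
unit. This is impossible, since a system of parameters is analytically
independent \cite[Thm.~14.5]{matsumura}.
\end{proof}

\begin{lemma}\label{L:limits}
Let $\cdots\to W_2\to W_1$ be a sequence of non-empty constructible subsets of
complex affine spaces, with transition maps given by polynomials. Then
$\varprojlim W_i$ is non-empty.
\end{lemma}

\begin{proof}
A decreasing sequence of non-empty constructible subsets of $\C^m$ has non-empty
intersection. Indeed, the Zariski closures stabilize, and each member then
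contains a dense open subset of a fixed irreducible variety. Countably many such
open subsets have a common point by Baire's theorem.

The images of the $W_j$ in $W_i$, for $j\geq i$, are constructible by
Chevalley's theorem. Their intersection $W_i'$ is therefore non-empty. The fiber
of $W_{i+1}$ over a point of $W_i'$ meets the image of every $W_j$ with $j>i$.
By the first paragraph it meets $W'_{i+1}$. So the maps $W'_{i+1}\to W_i'$ are
surjective, and the limit is non-empty.
\end{proof}

\end{document}
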